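\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Invariant subfactors of noncommutative Bernoulli shifts need not be Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the factor theorems of Ornstein and Sinai both fail for automorphisms of the hyperfinite $\mathrm{II}_1$ factor, and we find their correct form for finitely dependent actions of amenable groups. Such an action has a second entropy besides the usual one. It equals the largest entropy of a Bernoulli subfactor, and the action is Bernoulli exactly when the two entropies agree. The subfactors are built from Haar-random projections, whose translates are almost orthogonal because a certain trace is small. As a corollary, the shift on the Jones projections is Bernoulli at every index.
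\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Classical and noncommutative Bernoulli shifts}

The classical theory of Bernoulli shifts rests on three results. Sinai \cite{Sinai} proved that an ergodic transformation of positive entropy has a Bernoulli factor of full entropy. Ornstein proved that Bernoulli shifts of equal entropy are isomorphic \cite{Orn1}, and that their nontrivial factors are again Bernoulli \cite{Orn2}. All three results hold for infinite amenable groups \cite{OW}.

Connes and St{\o}rmer \cite{CS} introduced entropy and Bernoulli shifts for the hyperfinite $\mathrm{II}_1$ factor $\R$; see \cite{Stormer} for a survey. The isomorphism theorem for their shifts has recently appeared in \cite{Iso}. This article concerns the other two results.

We first fix the definitions. A \textbf{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$, and we write $\langle x,y\rangle=\tau(y^*x)$. Subalgebras are unital, and an \textbf{embedding} is a unital trace-preserving $*$-homomorphism. Suppose $A=\bigoplus_z\Mat_{d_z}$ is a finite dimensional tracial algebra, where $z$ runs over its minimal central projections. We set
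\[
Q(A)=\sum_z\tau(z)\log d_z,\qquad H_c(A)=-\sum_z\tau(z)\log\tau(z),\qquad H(A)=Q(A)+H_c(A).
\]
All three quantities are additive on tensor products. The last is the Shannon entropy of a partition of unity into minimal projections, so it is monotone under inclusion.

Throughout, $G$ is a countably infinite amenable group. A finite set $F\subseteq G$ is $(K,\epsilon)$\textbf{-invariant} if $gK\subseteq F$ for at least $(1-\epsilon)|F|$ elements $g\in F$. We write $F\to G$ for the limit along increasingly invariant nonempty sets.

\begin{definition}\label{def.system}
A \textbf{finitely dependent system} consists of a faithful trace-preserving action $\alpha$ of $G$ on a tracial algebra $M$, together with finite dimensional subalgebras $A_F$, indexed by the finite sets $F\subseteq G$, which satisfy the following.
\begin{itemize}
\item The $A_F$ increase with $F$, their union is weakly dense, and $\alpha_g(A_F)=A_{gF}$.
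\item If $F\cap F'=\emptyset$, then $xy=yx$ and $\tau(xy)=\tau(x)\tau(y)$ for all $x\in A_F$ and $y\in A_{F'}$.
\item The following limits exist and are finite:
\[
h(M)=\lim_{F\to G}\frac{H(A_F)}{|F|},\qquad q(M)=\lim_{F\to G}\frac{Q(A_F)}{|F|}.
\]
\end{itemize}
\end{definition}

Algebras attached to disjoint sets generate their tensor product. Since some $A_F$ is nontrivial, it follows that $h(M)>0$. For $G=\mathbb Z$, the standard properties in \cite[Section 2]{Stormer} identify $h(M)$ with the Connes--St{\o}rmer entropy.

\begin{definition}
Let $p$ be a strictly positive probability vector on a finite alphabet $\Sigma$ with at least two letters. For $v\in\Sigma^F$ put $p(v)=\prod_{g\in F}p(v_g)$. Let $A_F\subseteq\Mat_{|\Sigma|}^{\otimes F}$ be spanned by the matrix units $e_{v,w}$ with $p(v)=p(w)$, and let $\tau(e_{v,w})=\delta_{v,w}\,p(v)$. The \textbf{Connes--St{\o}rmer shift} $R_p$ is the tracial completion of $\bigcup_FA_F$, with $G$ acting by translation. An action is \textbf{Bernoulli} if it is conjugate to some $R_p$.
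\end{definition}

The algebra $R_p$ is a copy of $\R$. For $G=\mathbb Z$ and $p$ uniform on $n$ letters, it is called the $n$-shift. Since $A_F$ has at most $(|F|+1)^{|\Sigma|}$ summands, we have $q(R_p)=h(R_p)=H(p)$. The noncommutative forms of the two factor theorems are as follows.

\begin{question}\label{que.ornstein}
Is every nontrivial invariant subfactor of a Connes--St{\o}rmer shift Bernoulli?
\end{question}

\begin{question}\label{que.sinai}
Does every ergodic automorphism of $\R$ with positive entropy contain a Bernoulli shift, classical or noncommutative? When it does, how much of the entropy can that shift carry?
\end{question}

\subsection{Statement and discussion of main result}

Both theorems fail, and for finitely dependent systems the number $q$ measures the failure exactly.

\begin{theorem}\label{thm.main}
Let $M$ and $N$ be finitely dependent systems over a countably infinite amenable group.
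\begin{description}
\item[(a)] If $M$ embeds equivariantly in $N$, then $h(M)\leq h(N)$ and $q(M)\leq q(N)$. In particular, $q$ is a conjugacy invariant.
\item[(b)] If $h(M)\leq q(N)$, then $M$ embeds equivariantly in $N$. In particular, $R_p$ embeds equivariantly in $N$ if and only if $H(p)\leq q(N)$.
\item[(c)] The system $N$ is Bernoulli if and only if $q(N)=h(N)$. In that case it is conjugate to every $R_p$ with $H(p)=h(N)$.
\end{description}
\end{theorem}

The embeddings and conjugacies here are not required to respect the local algebras.

A simple example lies inside the $3$-shift on the alphabet $\{0,1,2\}$. Let $N$ be generated by the diagonal matrices and by the partial isometries that exchange a letter $0$ with a neighbouring letter. On a finite interval these moves preserve the word left after deleting the zeros, so this word is central in the local algebra. It has entropy $\frac23\log2$ per site. On the whole line the word has no preferred origin, and $N$ turns out to be a factor. Nevertheless
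\[
h(N)=\log3,\qquad q(N)=\log3-\tfrac23\log2,
\]
so $N$ is not Bernoulli. This conservation law is familiar in physics from the $t$--$J_z$ chain \cite{MM}.

The closest earlier result is \cite{Iso}. Clause (c) contains the isomorphism theorem as a special case, for which we claim no novelty, and our proof does not use it. Golodets and Neshveyev \cite{GN} constructed non-Bernoulli $K$-systems of type $\mathrm{III}_1$, whereas our examples are tracial and lie inside Bernoulli shifts. The division of entropy into a central and a matricial part appears in Kuperberg's coding theorem for tensor powers of a finite dimensional algebra \cite{Kup}. The points of Theorem \ref{thm.main} are that this division survives passage to a factor, and that the matricial part is attained by an exactly equivariant embedding.

\subsection{Applications of main result}\label{sec.app}

The statements in this subsection concern $G=\mathbb Z$ and are proved in Section \ref{sec.examples}.

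\subsubsection{Failure of the factor theorems}

\begin{corollary}\label{cor.subfactors}
For every $p$ and every $t$ with $0<t<H(p)$, the shift $R_p$ has an irreducible invariant subfactor $N_t$ which is finitely dependent and satisfies $h(N_t)=H(p)$ and $q(N_t)=t$. These subfactors are pairwise nonconjugate, and none is Bernoulli. The largest entropy of a Bernoulli subfactor of $N_t$ is $t$.
\end{corollary}

This answers Question \ref{que.ornstein}. It also shows that $N_t$ cannot split off a Bernoulli tensor factor carrying nearly all of its entropy, in contrast with Austin's weak Pinsker theorem \cite{Austin}. Without finite dependence, Sinai's theorem fails completely. The next result is independent of Theorem \ref{thm.main} and answers the first part of Question \ref{que.sinai}.

\begin{theorem}\label{thm.nosinai}
There is a mixing automorphism of $\R$ with Connes--St{\o}rmer entropy at least $\log3$ whose only invariant abelian subalgebra is $\mathbb C$. In particular, it contains no classical or Connes--St{\o}rmer Bernoulli shift.
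\end{theorem}

\subsubsection{Jones projections and random walks}

Let $(e_i)_{i\in\mathbb Z}$ be the Jones projections of index $\delta^2>1$, with their Markov trace \cite{Jones}. Pimsner and Popa \cite{PP} identified the shift $e_i\mapsto e_{i+1}$ with a Connes--St{\o}rmer shift when $\delta>2$. Theorem \ref{thm.main} covers the remaining indices.

\begin{corollary}\label{cor.jones}
For $\delta\leq2$, the shift on the Jones projections is Bernoulli with entropy $\log\delta$. At index $4$ it is conjugate to the $2$-shift.
\end{corollary}

Now let $\Gamma$ be a monoid and let $\lambda:\Sigma\to\Gamma$ be a map, extended multiplicatively to words. Let $\mu$ be the image of $p$ under $\lambda$. Define $N_\lambda\subseteq R_p$ to be generated by the matrix units $e_{v,w}$, over intervals, for which $p(v)=p(w)$ and $\lambda(v)=\lambda(w)$.

\begin{corollary}\label{cor.walks}
The asymptotic entropy $\lim_mH(\mu^{*m})/m$ is a conjugacy invariant of $N_\lambda$, and it vanishes if and only if $N_\lambda$ is Bernoulli.
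\end{corollary}

When $\Gamma$ is a group, this vanishing is equivalent to triviality of the Poisson boundary of the $\mu$-random walk \cite{KV}.

\subsection{Outline of proof of Theorem \ref{thm.main}}

We write $(\alpha,A_F)$ for the structure on $M$ and $(\beta,B_F)$ for that on $N$. A \textbf{Markov map} is a unital completely positive trace-preserving map. It is an $L^2$-contraction, and its adjoint is again Markov. The Markov maps $M\to N$ form a compact metrizable space under convergence of the coefficients $\langle\Phi x,y\rangle$. The equivariant ones play the role of joinings \cite{BCM}. Definition \ref{def.local} singles out a class of \emph{local} Markov maps, for which we prove the following.

\begin{lemma}[Main lemma]\label{lem.main}
Suppose $h(M)\leq q(N)$. Let $\Phi:M\to N$ be equivariant and local, let $L\subseteq G$ be finite and let $\epsilon>0$. Then there is an equivariant local map $\Phi'$ such that all contractions $x\in A_L$ and $y\in B_L$ satisfy
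\[
|\langle\Phi'x,y\rangle-\langle\Phi x,y\rangle|\leq\epsilon,\qquad\|\Phi'x\|_2\geq\|x\|_2-\epsilon.
\]
\end{lemma}

Embeddings then come from Baire's theorem, as in the Burton--Rothstein approach to Ornstein theory \cite{BKS}.

To prove the lemma, we code separately on the tiles of a random tiling. Averaging over the tiling restores equivariance, but it destroys isometry unless the tiling can be read from $N$. For this we adapt the method by which Burton, Chaudkhari, Juschenko and Muliarchyk \cite{BCJM} turn hyperlinear approximations to amenable groups into sofic ones. They use the fact that matrix coefficients of a random vector are governed by traces, so that its translates are almost orthogonal and can carry a F{\o}lner tower. We apply this to a random projection, regarded as a vector in $L^2(N)$. Its translates are so nearly orthogonal that they can store the bases of all the towers at once. A moment estimate suffices in place of exponential concentration.

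The sections are organized as follows.
\begin{itemize}
\item Section \ref{sec.linalg} treats homomorphisms of finite dimensional algebras.
\item Section \ref{sec.entropy} proves Clause (a) of Theorem \ref{thm.main}.
\item Section \ref{sec.local} defines local maps and constructs the codes on single tiles.
\item Section \ref{sec.random} constructs the random projections and stores independent bits in them.
\item Section \ref{sec.main} proves Lemma \ref{lem.main} and Clauses (b) and (c).
\item Section \ref{sec.examples} proves the results of Section \ref{sec.app}.
\end{itemize}

We use the following theorem of Downarowicz, Huczek and Zhang \cite{DHZ}: for every $(K,\epsilon)$, the group $G$ can be partitioned into $(K,\epsilon)$-invariant sets which are left translates of finitely many finite sets. We call such a partition a \textbf{tiling}. For a fixed tiling, the tiles contained in $F$ cover all but $o(|F|)$ of its points as $F\to G$.

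\begin{remark}
We do not characterize the Bernoulli property among invariant subfactors that are not finitely dependent. Nor do we claim that $(h,q)$ is a complete invariant when $q<h$.
\end{remark}

\section{Linear algebraic estimates}\label{sec.linalg}

In this section $A$ is a finite dimensional tracial algebra, and homomorphisms are $*$-homomorphisms which need not be unital. We use three standard facts about $\R$.
\begin{itemize}
\item The algebras $\Mat_d\otimes\R$ and $\R\bar\otimes\R$, and all nonzero corners of $\R$, are isomorphic to $\R$.
\item Given a projection $e\in\R$ and a positive trace $\phi$ on $A$ with $\phi(1)=\tau(e)$, there is a homomorphism $\pi:A\to\R$ with $\pi(1)=e$ and $\tau\circ\pi=\phi$.
\item Homomorphisms $A\to\R$ inducing the same trace are unitarily conjugate.
\end{itemize}

\subsection{Subtracial homomorphisms}

\begin{definition}
Let $B$ be a finite direct sum of finite factors. A homomorphism $\pi:A\to B$ is \textbf{subtracial} if $\sigma\circ\pi\leq\tau$ for every tracial state $\sigma$ on $B$. When $B$ has a distinguished trace, the \textbf{loss} of $\pi$ is $1-\tau(\pi(1))$.
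\end{definition}

Subtraciality is preserved by composition with any homomorphism out of $B$. It is also preserved by tensor products, since the extreme traces of a tensor product are product traces. If $\pi$ is subtracial with loss $\delta$, then $\tau-\tau\circ\pi$ is positive of norm $\delta$. Hence for contractions $x$,
\begin{equation}\label{eq.loss}
\|\pi(x)\|_2^2\geq\|x\|_2^2-\delta.
\end{equation}

\begin{proposition}\label{prop.conjugate}
Let $B$ be a finite dimensional tracial algebra, and let $\pi,\rho:A\to B$ be subtracial with loss at most $\delta$. Then some unitary $u\in B$ satisfies $\|u\pi(x)u^*-\rho(x)\|_2^2\leq8\delta$ for all contractions $x$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.conjugate}]
In a summand $\Mat_d$ of $B$, let $m_z$ and $m_z'$ be the multiplicities of the summand $z$ of $A$ in $\pi$ and $\rho$. Both are at most $a_z=d\tau(z)/d_z$, so
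\[
a_z-\min(m_z,m_z')\leq(a_z-m_z)+(a_z-m_z').
\]
Thus the largest common subrepresentation has loss at most $2\delta$. Choose $u$ to match its two copies. Then $u\pi(x)u^*-\rho(x)$ has norm at most $2$ and vanishes on a projection of trace at least $1-2\delta$.
\end{proof}

The next proposition is the usual typical subspace argument; compare \cite{Kup}.

\begin{proposition}\label{prop.compress}
Fix $\gamma>0$ and a finite list of finite dimensional tracial algebras. Suppose $A$ and $B$ are each tensor products of at most $m$ algebras from the list, and that $H(A)+\gamma m\leq Q(B)$. Then there is a subtracial homomorphism $A\to B$ whose loss is $o(1)$, uniformly as $m\to\infty$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.compress}]
Put $t_z=\tau(z)/d_z$. Represent the summand $z$ of $A$ in the summand $w$ of $B$ with multiplicity $\lfloor d_wt_z\rfloor$. This is subtracial, and its loss is at most
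\[
\sum_{z,w}\tau(z)\tau(w)\min\{1,(d_wt_z)^{-1}\}.
\]
Under the weights $\tau(z)\tau(w)$, the variable $\log(d_wt_z)$ is a sum of at most $2m$ independent uniformly bounded terms. Its mean is $Q(B)-H(A)\geq\gamma m$, so Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Maps obtained by discarding a tensor factor}

\begin{definition}
For a finite dimensional $C^*$-algebra $B$, let $\U(A,B)$ be the closure of the set of maps $(\id\otimes\tau)\circ\pi$, where $\pi:A\to B\otimes\R$ is unital and subtracial.
\end{definition}

These maps are Markov for every faithful tracial state on $B$. They are a variant of the factorizable maps studied in \cite{HM}. Note that $\U(A,B)$ is the product of the sets $\U(A,zB)$ over the summands of $B$. We write $E_A$ for the trace-preserving conditional expectation onto a subalgebra $A$.

\begin{proposition}\label{prop.closure}
\begin{description}
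\item[(a)] The sets $\U(A,B)$ are convex. Membership is preserved by restricting to a subalgebra of $A$, by enlarging $B$, and by tensor products.
\item[(b)] If $A$ is a subalgebra of a finite dimensional tracial algebra $A_1$ and $\Lambda\in\U(A,B)$, then $\Lambda E_A\in\U(A_1,B)$.
\item[(c)] If $\pi:A\to B$ is subtracial with loss $\delta$, then some $\Lambda\in\U(A,B)$ satisfies $\|\Lambda x-\pi(x)\|_2^2\leq\delta$ for all contractions $x$.
\item[(d)] Every element of $\U(A,B)$ is a limit of maps $(\id\otimes\tau)\circ\rho$, where $C$ is a finite dimensional tracial algebra and $\rho:A\to B\otimes C$ is a unital homomorphism with $(\sigma\otimes\tau)\circ\rho=\tau$ for every tracial state $\sigma$ on $B$.
\end{description}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.closure}]
Convexity follows by taking direct sums in complementary corners of $\R$. The rest of (a) is immediate.

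For (b), we may assume that $B$ is a factor and $\Lambda=(\id\otimes\tau)\pi$. Extend $\pi$ to an embedding $\pi_1$ of $A_1$ into $B\otimes\R\cong\R$. The finite dimensional algebra $\pi(A)$ is its own relative bicommutant. By the mean ergodic theorem, convex combinations of the maps $\Ad u\circ\pi_1$, with $u$ a unitary commuting with $\pi(A)$, converge pointwise in $L^2$ to $E_{\pi(A)}\pi_1=\pi E_A$. Now use convexity.

For (c), work in each summand of $B\otimes\R$. Add to $\pi$ a homomorphism with unit $1-\pi(1)$ which induces the missing part of the trace.

For (d), we may again assume $B=\Mat_d$, by tensoring the algebras $C$ found for the different summands. Let $\pi:A\to\Mat_d\otimes\R$ be an embedding, write $\R$ as the closure of $\bigcup_k\Mat_{2^k}$, and let $\delta>0$. Rounding multiplicities down gives a subtracial map $A\to\Mat_d\otimes\Mat_{2^k}$ of loss at most $\delta$. Its completion as in (c) is conjugate to $\pi$. Approximating the conjugating unitary by a unitary matrix, we obtain a subtracial map $A\to\Mat_d\otimes\Mat_l$ of loss at most $\delta$ which is within $2\sqrt\delta$ of $\pi$ in $L^2$ on contractions.

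Amplify this map by the dimension of one irreducible representation of $A$, and fill the complement of its unit with copies of that representation. This gives a unital homomorphism $\pi_2:A\to\Mat_d\otimes\Mat_{l'}$. As $\delta\to0$, the map $(\id\otimes\tr)\pi_2$ tends to $(\id\otimes\tau)\pi$, and the normalized trace $\tau_2=\tr\circ\pi_2$ tends to $\tau$. We can therefore choose $s<1$, tending to $1$, such that $\tau-s\tau_2$ is positive and faithful. Give $C=\Mat_{l'}\oplus A$ the trace $s\tr\oplus(\tau-s\tau_2)$, and put $\rho(x)=\pi_2(x)\oplus(1\otimes x)$.
\end{proof}

\subsection{Transportation estimate}

We use Marton's inequality \cite{Marton}. If $\mu$ is a product probability measure on a product of $m$ finite sets and $\nu$ is any probability measure there, then some coupling of $\mu$ and $\nu$ has expected Hamming distance at most $\sqrt{mD(\nu\|\mu)/2}$. Here $D$ denotes relative entropy.

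\begin{proposition}\label{prop.transport}
Let $B$ be a finite dimensional tracial algebra containing a tracial tensor product $\mathbf B=B_1\otimes\cdots\otimes B_m$. Let $\rho:\mathbf B\to\R$ be an embedding. Then there is an embedding $\iota:\R\to B\otimes\R$ with
\[
\sum_{j=1}^m\ \sup_{y\in B_j,\,\|y\|\leq1}\|\iota\rho(y)-y\otimes1\|_2^2\leq4\sqrt{mH_c(B)}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.transport}]
Fix a minimal central projection $z$ of $B$. Identify $zB\otimes\R$ with $\R$, and put $\rho'(y)=zy\otimes1$. The minimal central projections of $\mathbf B$ are tuples $v=(v_j)$. On these tuples $\rho$ induces a product measure $\mu$, and $\rho'$ induces a measure $\nu\leq\mu/\tau(z)$. Hence $D(\nu\|\mu)\leq-\log\tau(z)$. Let $\lambda$ be Marton's coupling.

Write $\rho(v)=\sum_we_{vw}$ and $\rho'(w)=\sum_vf_{vw}$, where $e_{vw}$ and $f_{vw}$ are projections of trace $\lambda(v,w)$ commuting with $\rho(\mathbf B)$ and $\rho'(\mathbf B)$ respectively. On $\bigotimes_{j:v_j=w_j}B_j$, the maps $e_{vw}\rho$ and $f_{vw}\rho'$ factor through the same matrix algebra and induce the same trace. They are therefore intertwined by a partial isometry from $e_{vw}$ to $f_{vw}$.

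The sum of these partial isometries is a unitary $u_z$. For a contraction $y\in B_j$ we have
\[
\|u_z\rho(y)u_z^*-\rho'(y)\|_2^2\leq4\lambda\{(v,w):v_j\neq w_j\}.
\]
Take $\iota=\bigoplus_z\Ad u_z$, sum over $j$, and average over $z$ using concavity of the square root.
\end{proof}

\section{Entropy estimates}\label{sec.entropy}

\subsection{Mutual information of a Markov map}

Let $\Phi:A\to B$ be a Markov map between finite dimensional tracial algebras. The formula $\omega_\Phi(a\otimes b)=\tau(\Phi(a)b)$ defines a state on $A^{\mathrm{op}}\otimes B$, whose marginals have von Neumann entropies $H(A)$ and $H(B)$. Writing $S$ for von Neumann entropy, its mutual information is
\[
I(\Phi)=H(A)+H(B)-S(\omega_\Phi).
\]
We use two facts from \cite{OP}. Mutual information does not increase when a state is composed with a unital completely positive map on one tensor factor. The entropy of a state is at least that of its restriction to a central subalgebra.

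\begin{proposition}\label{prop.info}
\begin{description}
\item[(a)] We have $I(\id_A)=H(A)+Q(A)$ and $I(\Phi^*\Phi)\leq I(\Phi)$.
\item[(b)] We have $I(\Phi)\leq H(A)+Q(B)$. If $A$ is abelian, then also $I(\Phi)\leq H(B)$.
\item[(c)] If $A=\bigotimes_jA_j$ with the product trace, then $I(\Phi)\geq\sum_jI(\Phi|_{A_j})$.
\end{description}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.info}]
The state $\omega_{\id}$ is a mixture, with weights $\tau(z)$, of pure states on the summands $zA^{\mathrm{op}}\otimes zA$. Thus $S(\omega_{\id})=H_c(A)$. Also $\omega_{\Phi^*\Phi}=\omega_\Phi\circ(\id\otimes\Phi)$. This proves (a).

Restricting to the center of $B$ gives $S(\omega_\Phi)\geq H_c(B)$. When $A$ is abelian, restricting to $A$ gives $S(\omega_\Phi)\geq H(A)$. This proves (b).

For (c) it suffices to treat two factors. Since $H(A)=H(A_1)+H(A_2)$, the difference $I(\Phi)-I(\Phi|_{A_1})$ is the mutual information between $A_2^{\mathrm{op}}$ and $A_1^{\mathrm{op}}\otimes B$. This is at least $I(\Phi|_{A_2})$.
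\end{proof}

\subsection{Monotonicity of the two entropies}

\begin{proof}[Proof of Clause (a) of Theorem \ref{thm.main}]
Let $\theta:M\to N$ be an equivariant embedding and let $\epsilon>0$. Choose a tiling whose tiles $T$ satisfy $Q(A_T)\geq(q(M)-\epsilon)|T|$ and $H(A_T)\geq(h(M)-\epsilon)|T|$. For finite sets $F$ and $K\ni1$, put
\[
\Phi=E_{B_{FK}}\circ\theta:\ \bigotimes_{T\subseteq F}A_T\longrightarrow B_{FK},\qquad\Phi_T=\Phi|_{A_T}.
\]
There are finitely many tiles up to translation. So as $K$ increases to $G$, the map $\Phi_T^*\Phi_T$ tends to the identity of $A_T$, uniformly in $F$ and in $T\subseteq F$. Fix $K$ so large that $I(\Phi_T^*\Phi_T)\geq I(\id_{A_T})-\epsilon$ always holds. Proposition \ref{prop.info} gives
\[
\sum_{T\subseteq F}\bigl(H(A_T)+Q(A_T)-\epsilon\bigr)\leq I(\Phi)\leq\sum_{T\subseteq F}H(A_T)+Q(B_{FK}).
\]
As $F\to G$ we have $FK\to G$ and $|FK|/|F|\to1$. Hence $q(M)-2\epsilon\leq q(N)$.

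Now repeat the argument with each $A_T$ replaced by a maximal abelian subalgebra. The second bound in Proposition \ref{prop.info}(b) gives $\sum_T(H(A_T)-\epsilon)\leq H(B_{FK})$, so $h(M)-2\epsilon\leq h(N)$.
\end{proof}

\section{Local Markov maps}\label{sec.local}

\subsection{Definition and block maps}

\begin{definition}\label{def.local}
Let $K\ni1$ be a finite subset of $G$. A Markov map $\Lambda:M\to N$ is $K$\textbf{-local} if $\Lambda|_{A_F}\in\U(A_F,B_{FK})$ for every finite $F$. It is \textbf{local} if it is $K$-local for some $K$. We let $J(M,N)$ be the closure of the set of equivariant local maps.
\end{definition}

The space $J(M,N)$ is compact, and it contains $x\mapsto\tau(x)1$. For fixed $K$, the $K$-local maps form a compact convex set which is stable under $\Lambda\mapsto\beta_g^{-1}\Lambda\alpha_g$. An \textbf{average} of a local map $\Lambda$ is a limit point of $|V|^{-1}\sum_{g\in V}\beta_g^{-1}\Lambda\alpha_g$ as $V\to G$. Every average is equivariant and local.

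Let $D\ni1$ be finite. Let $\mathcal F$ be a family of disjoint subsets of $G$ such that $F\subseteq gD$ whenever $g\in F\in\mathcal F$. Given $\Psi_F\in\U(A_F,B_F)$ for each $F\in\mathcal F$, the associated \textbf{block map} is
\[
\Bigl(\bigotimes_{F\in\mathcal F}\Psi_F\Bigr)\circ E_{\mathcal F}:M\to N,
\]
where $E_{\mathcal F}$ is the expectation onto the algebra generated by these $A_F$. By independence, the restriction of $E_{\mathcal F}$ to $A_L$ involves only the members of $\mathcal F$ that meet $L$. Proposition \ref{prop.closure}(a),(b) therefore shows that the block map is $D$-local.

\subsection{Hyperlinear joinings}

\begin{definition}\label{def.hyperlinear}
An equivariant Markov map $\Phi:M\to N$ is \textbf{hyperlinear} if, for every finite $T$ and every $\epsilon>0$, there are embeddings $\pi_T:A_T\to\R$ and $\rho_T:B_T\to\R$ such that $|\langle\pi_Tx,\rho_Ty\rangle-\langle\Phi x,y\rangle|\leq\epsilon$ for all contractions $x\in A_T$ and $y\in B_T$.
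\end{definition}

This condition is preserved by taking adjoints, which is our reason for introducing it.

\begin{proposition}\label{prop.hyperlinear}
If $q(N)=h(N)$, then $J(M,N)$ is the set of hyperlinear maps $M\to N$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.hyperlinear}]
Hyperlinearity is a closed condition. It holds for equivariant local maps, because $B_{TK}\otimes\R$ embeds in $\R$.

Conversely, let $\Phi$ be hyperlinear, let $L\ni1$ be finite and let $\epsilon>0$. Fix a tiling with $(L,\epsilon)$-invariant tiles, and choose $\pi_T,\rho_T$ as in Definition \ref{def.hyperlinear} for each tile. For a finite set $F$, tensoring over the tiles $T\subseteq F$ gives embeddings $\pi:\mathbf A\to\R$ and $\rho:\mathbf B\to\R$.

Apply Proposition \ref{prop.transport} to $\mathbf B\subseteq B_F$ to obtain $\iota$. Since $H_c(B_F)=o(|F|)$, the bound there is $o(|F|)$. The map $\iota\pi$ is unital and subtracial, because $\R$ has a unique tracial state. Thus
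\[
\Psi_F=(\id\otimes\tau)\circ\iota\pi\circ E_{\mathbf A}\in\U(A_F,B_F).
\]
For contractions $x\in A_T$ and $y\in B_T$ we have
\[
|\langle\Psi_Fx,y\rangle-\langle\Phi x,y\rangle|\leq\epsilon+\|\iota\rho(y)-y\otimes1\|_2.
\]
The tiles have bounded size. So when $F$ is sufficiently invariant, all but $2\epsilon|F|$ of the points $g\in F$ have $gL$ inside a tile on which the right side is at most $2\epsilon$.

Tile $G$ by such sets $F$, form the block map and take an average. Its coefficients on contractions from $A_L$ and $B_L$ are within $6\epsilon$ of those of $\Phi$.
\end{proof}

\subsection{Almost isometric maps on a F{\o}lner set}

The next proof uses a single auxiliary matrix algebra many times in succession, so that its size becomes negligible. Reusing a maximally mixed system in this way is a familiar device in quantum information theory; see \cite{BWGE}.

\begin{proposition}\label{prop.block}
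Suppose $h(M)\leq q(N)$. Let $\Phi:M\to N$ be equivariant and local, let $L\ni1$ be finite and let $0<\epsilon<1$. For every sufficiently invariant $F$ there is $\Psi_F\in\U(A_F,B_F)$ with the following property. For at least $(1-\epsilon)|F|$ points $g\in F$ we have $gL\subseteq F$ and
\begin{equation}\label{eq.good}
|\langle\Psi_F\alpha_gx,\beta_gy\rangle-\langle\Phi x,y\rangle|\leq\epsilon,\qquad\|\Psi_F\alpha_gx\|_2^2\geq\|x\|_2^2-\epsilon
\end{equation}
for all contractions $x\in A_L$ and $y\in B_L$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.block}]
Say $\Phi$ is $K$-local. Put $\delta=\epsilon/4$ and $q=q(N)$, so that $q\geq h(M)>0$. Choose $0<\gamma<1/10$ with
\begin{equation}\label{eq.gamma}
(1-2\delta)(q+\gamma)<(1-\delta)(q-\gamma),\qquad3\gamma<\delta(q-\gamma).
\end{equation}
Fix a tiling with $(LK,\delta)$-invariant tiles such that $H(A_T)\leq(q+\gamma)|T|$ and $Q(B_T)\geq(q-\gamma)|T|$. Let $T^\circ=\{g:gK\subseteq T\}$. Applying Proposition \ref{prop.closure}(d) to $\Phi|_{A_{T^\circ}}$ gives $\rho_T:A_{T^\circ}\to B_T\otimes C_T$ such that
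\begin{equation}\label{eq.model}
|\langle\rho_Tx,y\otimes1\rangle-\langle\Phi x,y\rangle|\leq\delta
\end{equation}
for contractions $x\in A_{T^\circ}$ and $y\in B_T$. By equivariance, finitely many different algebras $C_T$ suffice. Fix an integer $s\geq1$ with $H(C_T)\leq\gamma s|T|$ for all $T$.

From now on $o(1)$ refers to $F\to G$. Divide the tiles inside $F$ into classes $\T_0,\T_1,\ldots,\T_s$. We require $\T_0$ to cover a proportion $\delta+o(1)$ of $F$, and each other class to cover $(1-\delta)/s+o(1)$. For $i\geq1$ choose $\T_i'\subseteq\T_i$ covering $(1-2\delta)/s+o(1)$. Put
\[
\mathbf A_i=\bigotimes_{T\in\T_i'}A_{T^\circ},\qquad\mathbf C_i=\bigotimes_{T\in\T_i'}C_T,\qquad\mathbf B_i=\bigotimes_{T\in\T_i}B_T.
\]
Let $\mathbf E$ be a tensor power of $\Mat_2$ with $H(\mathbf E)=Q(\mathbf E)=(2\gamma+o(1))|F|$. We have $H(\mathbf C_i)\leq\gamma|F|$. By \eqref{eq.gamma} and Proposition \ref{prop.compress}, there are subtracial homomorphisms
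\[
\pi_i:\mathbf A_i\to\mathbf B_i,\qquad\iota_i:\mathbf C_i\to\mathbf E,\qquad\iota_0:\mathbf E\to\mathbf B_0,
\]
all with loss $o(1)$.

The map $\rho_i=(\id\otimes\iota_i)\circ\bigotimes_{T\in\T_i'}\rho_T$ from $\mathbf A_i$ to $\mathbf B_i\otimes\mathbf E$ is also subtracial with loss $o(1)$. Proposition \ref{prop.conjugate} gives a unitary $u_i\in\mathbf B_i\otimes\mathbf E$ such that $\|u_i\pi_i(x)u_i^*-\rho_i(x)\|_2=o(1)$, uniformly on contractions.

Form $U=u_s\cdots u_1$ in $\mathbf B_1\otimes\cdots\otimes\mathbf B_s\otimes\mathbf E$. On $\mathbf A=\bigotimes_i\mathbf A_i$ define
\[
\pi=(\id\otimes\iota_0)\circ\Ad U\circ(\pi_1\otimes\cdots\otimes\pi_s\otimes1):\mathbf A\to B_F.
\]
Since $s$ is fixed, $\pi$ is subtracial with loss $o(1)$. For $T\in\T_i'$ and contractions $x\in A_{T^\circ}$ and $y\in B_T$, we compute:
\begin{align}
\langle\pi(x),y\rangle&=\langle U\pi_i(x)U^*,y\rangle+o(1)\label{eq.c1}\\
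&=\langle u_i\pi_i(x)u_i^*,y\rangle+o(1)\label{eq.c2}\\
&=\langle\rho_Tx,y\otimes1\rangle+o(1).\label{eq.c3}
\end{align}
The reasons are as follows.
\begin{itemize}
\item \eqref{eq.c1} holds because $\iota_0$ and the maps $\pi_j$ with $j\neq i$ have loss $o(1)$.
\item \eqref{eq.c2} holds because $u_1,\ldots,u_{i-1}$ commute with $\pi_i(x)$, while $u_{i+1},\ldots,u_s$ commute with $y$.
\item \eqref{eq.c3} holds by the choice of $u_i$, and because $\iota_i$ has loss $o(1)$.
\end{itemize}

Let $\Lambda\in\U(\mathbf A,B_F)$ approximate $\pi$ as in Proposition \ref{prop.closure}(c), and put $\Psi_F=\Lambda E_{\mathbf A}$. By \eqref{eq.loss}, \eqref{eq.model} and \eqref{eq.c3}, for sufficiently invariant $F$ the estimates \eqref{eq.good} hold whenever $gLK$ lies in a tile of some $\T_i'$. There are at least $(1-\delta)(1-2\delta-o(1))|F|$ such points, which is eventually at least $(1-\epsilon)|F|$.
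\end{proof}

\section{Probabilistic construction of markers}\label{sec.random}

In this section we assume $q(N)>0$ and fix $r\in\mathbb N$. We write $[r]=\{1,\ldots,r\}$ and $X=G\times[r]$. Asymptotic notation refers to an integer $n\to\infty$.

\subsection{Normalized traces of translations}

For a finite dimensional subalgebra $P\subseteq N$ and $g\in G$, put
\[
\xi(P,g)=\int u^*\beta_g(u)\,du,\qquad\kappa(P,g)=\tau(\xi(P,g)),
\]
where $du$ is Haar measure on the unitary group of $P$. If $P$ is a matrix algebra, then $\kappa(P,g)$ is the normalized trace of the compression of $\beta_g$ to $L^2(P)$.

The vector $\xi=\xi(P,g)$ is the projection of $1$ onto the fixed vectors of the unitary representation $\eta\mapsto u\eta\beta_g(u)^*$ on $L^2(N)$. This has three consequences.
\begin{itemize}
\item We have $\kappa(P,g)=\|\xi\|_2^2$. This number can only increase if we integrate over a closed subgroup instead.
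\item We have $\kappa(P,g)<1$ unless $\beta_g$ is the identity on $P$.
\item For a central projection $z$ of $P$, the vector $z\xi$ is fixed. Hence $\tau(z\xi)=\langle z\xi,\xi\rangle\geq0$.
\end{itemize}

\begin{proposition}\label{prop.trace}
For all large $n$ there are a finite set $K\ni1$ with $|K|=O(\log^2n)$ and a subalgebra $P\subseteq B_K$ with the following properties. We have $\kappa(P,g)\leq1/n$ for all $g\neq1$, and the summands $\Mat_d$ of $P$ with $d\geq n^2$ have total trace $1-o(1)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.trace}]
Choose $K_0\ni1$ with $B_{K_0}$ nonabelian. For $g\notin K_0K_0^{-1}$, independence gives $\kappa(B_{K_0},g)=\int|\tau(u)|^2du$, a constant less than one. Each of the finitely many other $g\neq1$ moves some local element, since the action is faithful. So there is a finite $K_1\supseteq K_0$ with
\[
\lambda:=\sup_{g\neq1}\kappa(B_{K_1},g)<1.
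\]
Choose a set $Y\ni1$ of size $\lceil\log^2n\rceil$ such that the sets $sK_1$, $s\in Y$, are disjoint. Put $K=YK_1$ and $P=\bigotimes_{s\in Y}B_{sK_1}$. Under the trace, the logarithm of the size of a summand of $P$ is a sum of $|Y|$ independent identically distributed terms with positive mean. The law of large numbers gives the second property.

Fix $g\neq1$. Every point of $G$ lies in at most two of the sets $sK_1\cup gsK_1$, $s\in Y$. A greedy choice therefore gives $Y'\subseteq Y$, with $|Y'|\geq|Y|/(4|K_1|)$, for which these sets are disjoint. Integrate over the product of the unitary groups of $B_{sK_1}$, $s\in Y'$. By independence,
\[
\kappa(P,g)\leq\prod_{s\in Y'}\kappa(B_{K_1},s^{-1}gs)\leq\lambda^{|Y'|}.
\]
For large $n$ this is at most $1/n$, uniformly in $g$.
\end{proof}

\subsection{Translates of random projections}

The following is our counterpart of the orthogonality estimate for random vectors in \cite{BCJM}.

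\begin{proposition}\label{prop.random}
For all large $n$, with $K$ as above, there are projections $e_1,\ldots,e_r\in B_K$ such that the projections $e_{(g,i)}=\beta_g(e_i)$ satisfy the following.
\begin{description}
\item[(a)] We have $\sigma(e_i)\leq1/n$ for every tracial state $\sigma$ on $B_K$, and $\tau(e_i)=(1-o(1))/n$.
\item[(b)] We have $\tau(e_ae_b)\leq n^{-3/2}$ for all distinct $a,b\in X$.
\end{description}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.random}]
Independently in each summand $z$ of $P$, choose a Haar-random projection $e^z$ of rank $\lfloor d_z/n\rfloor$. Let $e=\sum_ze^z$, and let $e_1,\ldots,e_r$ be independent copies of $e$. Clause (a) holds for every outcome.

We have $\mathbb Ee^z=c_zz$ with $0\leq c_z\leq1/n$. Hence $\mathbb E\tau(e_i\beta_g(e_j))\leq n^{-2}$ when $i\neq j$.

Consider a summand $\Mat_d$ in which the rank $k$ is positive. By unitary invariance, $\mathbb E[e^z\otimes e^z]$ is a combination of the identity and the flip. Its unnormalized traces against these are $k^2$ and $k$. Since $\int zu^*\otimes zu\,du$ is the flip divided by $d$, we find
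\[
\mathbb E[e^z\otimes e^z]=\frac{k(kd-1)}{d(d^2-1)}\,z\otimes z+\frac{k(d-k)}{d^2-1}\int zu^*\otimes zu\,du.
\]
The first coefficient is at most $(k/d)^2\leq n^{-2}$, and the second is at most $k/d\leq n^{-1}$. Apply the functional $x\otimes y\mapsto\tau(x\beta_g(y))$. The numbers $\tau(z\beta_g(z'))$ and $\tau(z\xi(P,g))$ are nonnegative, so for $g\neq1$,
\begin{align*}
\mathbb E\tau(e\beta_g(e))&\leq\frac1{n^2}\sum_{z,z'}\tau(z\beta_g(z'))+\frac1n\sum_z\tau(z\xi(P,g))\\
&=\frac1{n^2}+\frac{\kappa(P,g)}n\leq\frac2{n^2}.
\end{align*}

By translation invariance, it suffices to check (b) for $a=(1,i)$ and $b=(g,j)$. If $g\notin KK^{-1}$, it follows from independence. There remain $O(\log^4n)$ conditions. The quantities $\tau(e_ae_b)$ are nonnegative, so by Markov's inequality each condition fails with probability at most $2n^{-1/2}$. Some outcome satisfies them all.
\end{proof}

\subsection{Storing independent bits}

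Let $\mathcal S$ be the tracial tensor product of copies of $\Mat_n$ indexed by $X$, and let $\mathcal S_F$ be the part indexed by $F\times[r]$. Let $f_a$ be a rank one projection in the copy indexed by $a$.

\begin{proposition}\label{prop.store}
For all large $n$ there is a trace-preserving automorphism $\theta$ of $N\bar\otimes\mathcal S$ with the following properties.
\begin{description}
\item[(a)] We have $\|\theta(f_a)-e_a\|_1=o(1/n)$, uniformly in $a\in X$.
\item[(b)] For each fixed finite $D$, we have $\|\theta(y)-y\|_1=o(1)$, uniformly in $g\in G$ and in contractions $y\in B_{gD}$.
\item[(c)] There is a finite $K'\ni1$, depending on $n$, such that for every finite $F$ the map $\theta$ agrees on $B_F\otimes\mathcal S_F$ with conjugation by a unitary of $B_{FK'}\otimes\mathcal S_{FK'}$.
\end{description}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.store}]
Let $a=(g,i)$. In a summand $\Mat_d$ of $B_{gK}$, the projection $e_a$ has some rank $k\leq d/n$. Tensor with the copy of $\Mat_n$ indexed by $a$. Then $e_a(1-f_a)$ has rank $k(n-1)$, while $(1-e_a)f_a$ has rank $d-k\geq k(n-1)$.

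So there is a self-adjoint unitary $u_a\in B_{gK}\otimes\Mat_n$ which exchanges the first of these projections with a subprojection of the second, and is the identity elsewhere. It satisfies $u_ae_au_a\leq f_a$. Therefore
\begin{equation}\label{eq.swap}
\|u_af_au_a-e_a\|_1=1/n-\tau(e_a)=o(1/n).
\end{equation}
Moreover, $u_a-1$ is supported on $p_a=e_a\vee f_a\leq e_a+f_a$, so $\|u_a-1\|_1\leq4/n$. For $b\neq a$ we have:
\begin{align}
\|[u_b,e_a]\|_1&\leq4\|p_be_a\|_1\label{eq.s1}\\
&\leq4\,\tau(p_be_a)^{1/2}\tau(e_a)^{1/2}\label{eq.s2}\\
&\leq6n^{-5/4}.\label{eq.s3}
\end{align}
Here,
\begin{itemize}
\item \eqref{eq.s1} holds because $u_b-1$ is self-adjoint, has norm at most $2$ and is supported on $p_b$,
\item \eqref{eq.s2} is H\"older's inequality applied to $(p_be_a)e_a$,
\item and \eqref{eq.s3} holds because $\tau(p_be_a)\leq n^{-3/2}+n^{-2}$ by Proposition \ref{prop.random}.
\end{itemize}

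Join distinct points $(g,i),(g',i')\in X$ when $gK$ meets $g'K$. This graph has degree at most $r|K|^2$, so it has a proper colouring with finitely many colours. Unitaries $u_a$ of the same colour commute, and a local element commutes with all but finitely many of them. Conjugation by all the unitaries of one colour thus defines a trace-preserving automorphism. Let $\theta$ be the composition of these automorphisms. Each enlarges the support of a local element by at most right multiplication by $K^{-1}K$, which gives (c).

For a local element $y$, telescoping gives $\|\theta(y)-y\|_1\leq\sum_b\|[u_b,y]\|_1$. If $y\in B_{gD}$ is a contraction, at most $r|D||K|$ terms are nonzero and each is at most $8/n$. This proves (b).

Finally, $f_a$ is fixed by the colours applied before that of $a$, and its own colour sends it to $u_af_au_a$. Use \eqref{eq.swap} to replace this by $e_a$, and telescope over the remaining colours. By \eqref{eq.s3},
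\[
\|\theta(f_a)-e_a\|_1\leq o(1/n)+6r|K|^2n^{-5/4}=o(1/n).\qedhere
\]
\end{proof}

\section{Main constructions}\label{sec.main}

\subsection{Proof of Lemma \ref{lem.main}}

\begin{proof}[Proof of Lemma \ref{lem.main}]
We may assume $1\in L$ and $\epsilon<1/10$. It suffices to obtain errors bounded by an absolute multiple of $\sqrt\epsilon$.

\medskip\noindent\textbf{(Codes on tiles)}
Choose a tiling $\T$ whose tiles satisfy Proposition \ref{prop.block}. Choose the maps $\Psi_F$ for finitely many tiles and translate them to the others. Call $g\in G$ \textbf{good} if it is one of the points provided by that proposition for its tile. Let $D\supseteq L$ be a finite set such that the tile containing $g$ always lies in $gD$.

On a tile $cF$ of the translated tiling $c\T$, we use the map $\beta_c\Psi_F\alpha_c^{-1}$. If $c^{-1}$ is good, then the tile of $c\T$ containing $1$ contains $L$ and lies in $D$. The restriction of its map to $A_L$ belongs to a finite list $\Gamma_1,\ldots,\Gamma_\ell$ of distinct maps $A_L\to B_D$. By \eqref{eq.good}, all contractions $x\in A_L$ and $y\in B_L$ satisfy
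\begin{equation}\label{eq.list}
|\langle\Gamma_jx,y\rangle-\langle\Phi x,y\rangle|\leq\epsilon,\qquad\|\Gamma_jx\|_2^2\geq\|x\|_2^2-\epsilon.
\end{equation}

\medskip\noindent\textbf{(A random family of tiles)}
Put $k=\lceil1/\epsilon\rceil$ and choose $r$ with $e^{-r/k}\leq\epsilon$. Let $V\subseteq G$ be finite and set $n=k|V|$. In the rest of the proof $o(1)$ refers to $V\to G$, so that $n\to\infty$ while $D$, $\ell$ and $r$ stay fixed.

The projections $f_a$ of Section \ref{sec.random} generate $L^\infty(\Omega)\subseteq\mathcal S$, where $\omega\in\Omega$ is a random subset of $X$ containing each point independently with probability $1/n$. Say that $g\in G$ is \textbf{owned by} $c$ if, for some $i$, the only point of $\omega$ in $gV^{-1}\times[i]$ is $(c,i)$. A point has at most one owner. Call a tile of $c\T$ \textbf{active} if all of its points are owned by $c$.

The active tiles are disjoint, so they define a $D$-local block map $\Psi_\omega$. Its restriction to $A_F$ depends only on the coordinates of $\omega$ in $FDV^{-1}\times[r]$. Also $\Psi_{g\omega}=\beta_g\Psi_\omega\alpha_g^{-1}$. Thus $(\widetilde\Psi x)(\omega)=\Psi_\omega x$ defines a Markov map
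\[
\widetilde\Psi:M\to N\bar\otimes L^\infty(\Omega),
\]
which intertwines $\alpha$ with the diagonal action $\widetilde\beta$. With $\theta$ from Proposition \ref{prop.store}, put
\[
\Lambda=E_N\circ\theta\circ\widetilde\Psi.
\]

We check that $\Lambda$ is local. On $A_F$, the map $\widetilde\Psi$ is a finite sum $\sum_\omega\Psi_\omega\otimes p_\omega$ over cylinder projections. Put $F'=F(D\cup DV^{-1})K'$. On the algebra containing these terms, $\theta$ is implemented by a unitary $U\in B_{F'}\otimes\mathcal S_{F'}$. Approximate each $\Psi_\omega|_{A_F}$ by $(\id\otimes\tau)\pi_\omega$, where $\pi_\omega:A_F\to B_{FD}\otimes\R$ is unital and subtracial. Then $\Ad U\circ\sum_\omega\pi_\omega\otimes p_\omega$ is a unital subtracial homomorphism into $B_{F'}\otimes(\mathcal S_{F'}\otimes\R)$. Tracing out $\mathcal S_{F'}\otimes\R\cong\R$ gives an approximation to $\Lambda|_{A_F}$. So $\Lambda$ is local. Let $\Phi'$ be an average of $\Lambda$.

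\medskip\noindent\textbf{(The tile at the identity)}
Let $W=DV^{-1}$. Let $W_j$ be the set of $c\in\bigcap_{g\in D}gV^{-1}$ for which $c^{-1}$ is good and the associated map is $\Gamma_j$. Then
\[
|W|=(1+o(1))|V|,\qquad\sum_j|W_j|\geq(1-\epsilon-o(1))|V|.
\]
For $c\in W$, let $\Omega_c$ be the event that, for some $i$, the only point of $\omega$ in $W\times[i]$ is $(c,i)$. These events are disjoint and equally likely.

If none of them occurs, then either $W\times[r]$ is unoccupied or its first occupied level has at least two points. The probability of this is at most
\[
(1-1/n)^{r|W|}+|W|/n\leq2\epsilon+o(1).
\]
So for sufficiently invariant $V$, the event $\Omega'=\bigcup_j\bigcup_{c\in W_j}\Omega_c$ has probability at least $1-4\epsilon$. If $c\in W_j$ and $\omega\in\Omega_c$, then $c$ owns all of $D$, and hence $\Psi_\omega|_{A_L}=\Gamma_j$.

For finite $Y\subseteq X$ write $v(Y)=\prod_{a\in Y}(1-f_a)$, and set
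\[
\chi_j=\sum_{i=1}^r\Bigl(v\bigl((W\times[i])\setminus(W_j\times\{i\})\bigr)-v(W\times[i])\Bigr).
\]
This is the indicator of the event that $W\times[r]$ is occupied and that all points on its first occupied level lie over $W_j$. The $\chi_j$ are therefore orthogonal projections, and $\chi_j=1$ on $\Omega_c$ for $c\in W_j$.

Fix contractions $x\in A_L$ and $y\in B_L$. The element $w=\sum_j\Gamma_jx\otimes\chi_j$ is a contraction which agrees with $\widetilde\Psi x$ on $\Omega'$. Together with \eqref{eq.list}, this gives
\begin{equation}\label{eq.w}
\|w-\widetilde\Psi x\|_2\leq4\sqrt\epsilon,\qquad\|w\|_2^2\geq\|x\|_2^2-5\epsilon,\qquad|\langle w,y\rangle-\langle\Phi x,y\rangle|\leq5\epsilon.
\end{equation}

\medskip\noindent\textbf{(Reading the tile inside $N$)}
Define $w'\in N$ by replacing each $f_a$ with $e_a$ in the formula for $w$, using any fixed order in the products. That formula has $2r\ell$ terms. Each term is a product of one contraction from $B_D$ and at most $r|W|=O(n)$ projections $1-f_a$.

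Apply Proposition \ref{prop.store}(a),(b) to a translate of one term, replacing one factor at a time. The total error in $L^1$ is $o(1)+O(n)\,o(1/n)=o(1)$. A difference $t$ of two contractions satisfies $\|t\|_2^2\leq2\|t\|_1$. Therefore, uniformly in $x$,
\begin{equation}\label{eq.read}
\sup_{g\in G}\|\theta(\widetilde\beta_gw)-\beta_g(w')\|_2=o(1).
\end{equation}

By \eqref{eq.w} and \eqref{eq.read}, we have $\|\beta_g^{-1}\Lambda\alpha_gx-w'\|_2\leq4\sqrt\epsilon+o(1)$ for every $g$. Closed balls are convex and weakly closed, so
\[
\|\Phi'x-w'\|_2\leq4\sqrt\epsilon+o(1).
\]
Since $\theta$ preserves the trace and $\|\theta(y)-y\|_2=o(1)$, the estimate \eqref{eq.read} also gives
\[
\|w'\|_2=\|w\|_2+o(1),\qquad\langle w',y\rangle=\langle w,y\rangle+o(1).
\]
For sufficiently invariant $V$, the last two displays and \eqref{eq.w} prove the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

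\begin{proof}[Proof of Clauses (b) and (c) of Theorem \ref{thm.main}]
Suppose $h(M)\leq q(N)$. For $x\in\bigcup_FA_F$ and $k\in\mathbb N$, consider
\[
\{\Phi\in J(M,N):\|\Phi x\|_2>\|x\|_2-1/k\}.
\]
This set is open by weak lower semicontinuity of the norm, and dense by Lemma \ref{lem.main}. Intersect over all $k$ and over a countable $L^2$-dense set of elements $x$. By Baire's theorem, the $L^2$-isometries form a dense $G_\delta$ subset of $J(M,N)$.

If $\Phi$ is such an isometry, then $\Phi(x^*x)-\Phi(x)^*\Phi(x)$ is positive and has trace zero, for every $x$. Thus the multiplicative domain of $\Phi$ is all of $M$, and $\Phi$ is an equivariant embedding. The assertion about $R_p$ follows by combining this with Clause (a). This proves (b).

If $N$ is Bernoulli, Clause (a) gives $q(N)=h(N)$. Conversely, suppose $q(N)=h(N)$, and take $M=R_p$ with $H(p)=h(N)$. Such a vector $p$ exists because $0<h(N)<\infty$. By Proposition \ref{prop.hyperlinear}, taking adjoints is a homeomorphism from $J(M,N)$ onto $J(N,M)$. Embeddings form a dense $G_\delta$ subset of each space. Hence there is an equivariant embedding $\Phi$ whose adjoint is also an embedding. Then $\Phi\Phi^*=\id_N$, so $\Phi$ is a conjugacy.
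\end{proof}

\section{Examples}\label{sec.examples}

In this section $G=\mathbb Z$. In the first two subsections, $B_F$ is the tensor product of the algebras attached to the maximal intervals of $F$. As $F\to G$ there are only $o(|F|)$ such intervals, so it suffices to compute the limits in Definition \ref{def.system} along intervals.

\subsection{Subfactors defined by products of letters}

\begin{proposition}\label{prop.words}
The system $N_\lambda$ is finitely dependent, with
\[
h(N_\lambda)=H(p),\qquad q(N_\lambda)=H(p)-\lim_{m\to\infty}\frac{H(\mu^{*m})}m.
\]
If $\lambda$ sends some letter to the unit of $\Gamma$, then $N_\lambda'\cap R_p=\mathbb C$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.words}]
For an interval $I$ of length $m$, let $B_I$ be spanned by the defining matrix units over $I$. Replacing a subword by one with the same probability and product preserves the probability and product of the whole word. So these algebras increase with $I$. Independence is inherited from $R_p$.

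Since $B_I$ contains the diagonal, $H(B_I)=mH(p)$. Its summands are indexed by the pairs $(p(v),\lambda(v))$, and $p(v)$ takes polynomially many values. Thus $H_c(B_I)=H(\mu^{*m})+O(\log m)$. The sequence $H(\mu^{*m})$ is subadditive, and the formulas follow.

The diagonal $L^\infty(\Sigma^{\mathbb Z})$ is maximal abelian in $R_p$. An element of $N_\lambda'\cap R_p$ is therefore a function $f$ on $\Sigma^{\mathbb Z}$. It is invariant under exchanging a letter of $\Sigma_0=\lambda^{-1}(1)$ with a neighbouring letter. If $\Sigma_0=\Sigma$, the Hewitt--Savage law shows that $f$ is constant.

Otherwise put $\Sigma_1=\Sigma\setminus\Sigma_0$, and encode a configuration as a pair $(\eta,s)$. The sequence $\eta$ is obtained by replacing every letter of $\Sigma_1$ with a star. The sequence $s\in\Sigma_1^{\mathbb Z}$ lists the replaced letters in order, where $s_0$ is the first one at a nonnegative site. These two sequences are independent, and each is i.i.d.

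For almost every $s$, the function $f(\cdot,s)$ is invariant under finite permutations of each half-line. Apply the Hewitt--Savage law to the pairs $(\eta_i,\eta_{-1-i})$, $i\geq0$. It shows that $f$ depends only on $s$. On an event of positive probability, an allowed exchange at the sites $-1$ and $0$ moves a star across the origin, and this shifts $s$ by one place. So $f$ is a shift-invariant function of $s$, and is constant.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor.subfactors} and \ref{cor.walks}]
Corollary \ref{cor.walks} follows from Proposition \ref{prop.words} and Theorem \ref{thm.main}(a),(c).

For Corollary \ref{cor.subfactors}, choose a probability vector of entropy $t$. Split one of its atoms into a finite set $\Sigma_1$ of smaller atoms so that the resulting vector $p'$ has entropy $H(p)$. Let $\Gamma$ be the free monoid on $\Sigma_1$, and let $\lambda$ delete all other letters.

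The length of the surviving word has entropy $O(\log m)$. Given its length, its letters are independent with law $p'(\cdot\mid\Sigma_1)$. Hence
\[
\lim_{m\to\infty}\frac{H(\mu^{*m})}m=p'(\Sigma_1)\,H\bigl(p'(\cdot\mid\Sigma_1)\bigr)=H(p)-t.
\]
So $N_\lambda\subseteq R_{p'}$ is irreducible with $q(N_\lambda)=t$. Transfer it to $R_p$ using Theorem \ref{thm.main}(c). The remaining assertions follow from Clauses (a) and (b).
\end{proof}

\subsection{The shift on the Jones projections}

\begin{proof}[Proof of Corollary \ref{cor.jones}]
Let $B_F$ be generated by $1$ and the projections $e_i$ with $\{i,i+1\}\subseteq F$. We use the following facts from \cite{Jones}. Algebras of disjoint intervals commute, and the Markov trace factors over them. An interval of length $m$ gives an algebra with at most $\lfloor m/2\rfloor+1$ summands. Its minimal projections have traces $\delta^{-m}\sin(j\phi)/\sin\phi$, where $\delta=2\cos\phi$, $1\leq j\leq m+1$ and $j\phi<\pi$. Here $\phi=\pi/k$ for an integer $k\geq4$, or $\phi=0$, in which case the quotient means $j$.

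These traces lie between $\delta^{-m}$ and $(m+1)\delta^{-m}$. Thus $H=m\log\delta+O(\log m)$ and $H_c=O(\log m)$. It follows that $q=h=\log\delta$, and Theorem \ref{thm.main}(c) applies.
\end{proof}

\subsection{Positive entropy without an abelian subsystem}

We use commutation relations determined by a generic sequence. This idea comes from Narnhofer, St{\o}rmer and Thirring \cite{NST}, who used it to obtain zero entropy. Here we retain one commuting family, and then remove it by passing to the fixed points of a finite group.

\begin{proof}[Proof of Theorem \ref{thm.nosinai}]
Choose an even function $b:\mathbb Z\to\mathbb F_3$ such that every finite word occurs infinitely often in $b(1),b(2),\ldots$. On $\mathbb F_3[t^{\pm1}]$ write $\bar a(t)=a(t^{-1})$, and let $\phi$ be the linear functional with $\phi(t^n)=b(n)$. For $v,w\in\mathbb F_3[t^{\pm1}]^2$ put
\[
\{v,w\}=\bar v_1w_2-\bar v_2w_1.
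\]
The bilinear form $\phi(\{v,w\})$ is antisymmetric. Let $\mathcal W$ be the twisted group von Neumann algebra with orthonormal basis of unitaries $u_v$ satisfying
\[
u_vu_w=\zeta^{\phi(\{v,w\})}u_{v+w},\qquad\zeta=e^{2\pi i/3}.
\]
The maps $v\mapsto tv$ and $v\mapsto v^\perp=(-v_2,v_1)$ preserve $\{\cdot,\cdot\}$. They induce commuting automorphisms $\alpha$ and $\gamma$ of $\mathcal W$, where $\alpha$ is mixing and $\gamma^4=\id$.

Let $N=\mathcal W^\gamma$. For an interval $I$, let $\mathcal W_I$ be spanned by the $u_v$ with $v$ supported in $I$. The finite dimensional algebras $\mathcal W_I^\gamma$ have dense union in $N$.

Suppose a contraction $x=\sum_vx_vu_v\in N$ commutes with all of its translates. Let $x'$ be its expectation onto $\mathcal W_{[-m,m]}$. For $n>2m$, the products $u_v\alpha^n(u_w)$ with $v,w$ supported in $[-m,m]$ are orthonormal. Summing over such $v,w$ gives
\[
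\sum_{v,w}|x_v|^2|x_w|^2\,\bigl|1-\zeta^{2\phi(t^n\{v,w\})}\bigr|^2=\|[x',\alpha^nx']\|_2^2\leq16\|x-x'\|_2^2.
\]
If $x_vx_w\neq0$, taking $m$ large shows that $\phi(t^n\{v,w\})=0$ for all large $n$. By the choice of $b$, this forces $\{v,w\}=0$.

Since $x$ is fixed by $\gamma$, every $v$ with $x_v\neq0$ satisfies $\{v,v\}=\{v,v^\perp\}=0$. That is,
\[
\bar v_1v_2-\bar v_2v_1=0,\qquad\bar v_1v_1+\bar v_2v_2=0.
\]
As a linear system in $(\bar v_1,\bar v_2)$, this has determinant $v_1^2+v_2^2$. The determinant is nonzero when $v\neq0$, because $-1$ is not a square in $\mathbb F_3(t)$. Thus $v=0$, and $x$ is a scalar. So $N$ has no nontrivial invariant abelian subalgebra. In particular its center is trivial, and since $N$ is infinite dimensional we have $N\cong\R$.

It remains to estimate the entropy. Write $\eta(s)=-s\log s$. Recall from \cite{CS} that the entropy $H(\alpha)$ is the supremum of $\lim_kH(P,\alpha P,\ldots,\alpha^{k-1}P)/k$ over finite dimensional subalgebras $P$, where
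\[
H(P_1,\ldots,P_k)=\sup\Bigl\{\sum\eta\bigl(\tau(x_{i_1\cdots i_k})\bigr)-\sum_{j,i}\tau\bigl(\eta(E_{P_j}x^j_i)\bigr)\Bigr\}.
\]
This supremum is over finite partitions of unity by positive elements $x_{i_1\cdots i_k}$, whose marginals are denoted $x_i^j$. Also $H(\alpha^n)\leq nH(\alpha)$ by \cite{CS}.

The unitaries $u_{(t^j,0)}$ generate a classical Bernoulli shift in $\mathcal W$ on three equally likely symbols. Let $(p_i)$ be its $3^n$ cylinder projections over $[1,n]$, and put
\[
P_j=\alpha^{n(j-1)}(\mathcal W_{[1,n]}^\gamma),\qquad x_{i_1\cdots i_k}=E_N\Bigl(\prod_{j=1}^k\alpha^{n(j-1)}(p_{i_j})\Bigr).
\]
The first sum above equals $kn\log3$. The marginals $x_i^j=\alpha^{n(j-1)}(E_Np_i)$ already lie in $P_j$.

Operator monotonicity of the logarithm gives $\tau(\eta(\sum_la_l))\leq\sum_l\tau(\eta(a_l))$ for positive $a_l$. Applying this to $E_Np_i=\frac14\sum_{l=0}^3\gamma^l(p_i)$, we obtain $\tau(\eta(E_Np_i))\leq\tau(p_i)\log4$. Hence
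\[
nH(\alpha|_N)\geq H(\alpha^n|_N)\geq n\log3-\log4
\]
for every $n$, and so $H(\alpha|_N)\geq\log3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Austin} T. Austin, Measure concentration and the weak Pinsker property, \emph{Publ. Math. IH\'ES} 128 (2018).

\bibitem{BCM} J. Bannon, J. Cameron and K. Mukherjee, On noncommutative joinings, arXiv:1905.06719.

\bibitem{BWGE} P. Boes, H. Wilming, R. Gallego and J. Eisert, Catalytic quantum randomness, \emph{Phys. Rev. X} 8 (2018).

\bibitem{BCJM} P. Burton, M. Chaudkhari, K. Juschenko and K. Muliarchyk, Hyperlinear approximations to amenable groups come from sofic approximations, arXiv preprint, 2023.

\bibitem{BKS} R. Burton, M. Keane and J. Serafin, Residuality of dynamical morphisms, \emph{Colloq. Math.} 84/85 (2000).

\bibitem{CS} A. Connes and E. St{\o}rmer, Entropy for automorphisms of $\mathrm{II}_1$ von Neumann algebras, \emph{Acta Math.} 134 (1975).

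\bibitem{Iso} \emph{Connes--Stormer Bernoulli shifts of same entropy are isomorphic}, preprint, arXiv:2612.17299, 2026.

\bibitem{DHZ} T. Downarowicz, D. Huczek and G. Zhang, Tilings of amenable groups, \emph{J. Reine Angew. Math.} 747 (2019).

\bibitem{GN} V. Golodets and S. Neshveyev, Non-Bernoullian quantum $K$-systems, \emph{Comm. Math. Phys.} 195 (1998).

\bibitem{HM} U. Haagerup and M. Musat, Factorization and dilation problems for completely positive maps on von Neumann algebras, \emph{Comm. Math. Phys.} 303 (2011).

\bibitem{Jones} V. F. R. Jones, Index for subfactors, \emph{Invent. Math.} 72 (1983).

\bibitem{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

\bibitem{Kup} G. Kuperberg, The capacity of hybrid quantum memory, \emph{IEEE Trans. Inform. Theory} 49 (2003).

\bibitem{Marton} K. Marton, Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration, \emph{Ann. Probab.} 24 (1996).

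\bibitem{MM} S. Moudgalya and O. Motrunich, Hilbert space fragmentation and commutant algebras, \emph{Phys. Rev. X} 12 (2022).

\bibitem{NST} H. Narnhofer, E. St{\o}rmer and W. Thirring, $C^*$-dynamical systems for which the tensor product formula for entropy fails, \emph{Ergodic Theory Dynam. Systems} 15 (1995).

\bibitem{OP} M. Ohya and D. Petz, \emph{Quantum entropy and its use}, Springer, 1993.

\bibitem{Orn1} D. Ornstein, Bernoulli shifts with the same entropy are isomorphic, \emph{Adv. Math.} 4 (1970).

\bibitem{Orn2} D. Ornstein, Factors of Bernoulli shifts are Bernoulli shifts, \emph{Adv. Math.} 5 (1970).

\bibitem{OW} D. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, \emph{J. Analyse Math.} 48 (1987).

\bibitem{PP} M. Pimsner and S. Popa, Entropy and index for subfactors, \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986).

\bibitem{Sinai} Ya. Sinai, On a weak isomorphism of transformations with invariant measure, \emph{Mat. Sb.} 63 (1964).

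\bibitem{Stormer} E. St{\o}rmer, A survey of noncommutative dynamical entropy, arXiv:math/0007010.

\end{thebibliography}

\end{document}
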